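\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Negatively curved K\"ahler metrics]{On the existence of complete K\"ahler metrics \\ of negative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which simply connected complex manifolds carry a complete K\"ahler metric of negative sectional curvature. They are exactly the manifolds having a strictly plurisubharmonic Morse exhaustion with a single critical point. In particular such metrics exist on the polydisc, on every convex domain and on Teichm\"uller space.

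We also show that every strongly pseudoconvex domain in $\C^2$ bounded by a smooth $3$-sphere has a complete negatively pinched K\"ahler metric, and that an analytic disc in the boundary of a smooth convex domain does not exclude a negative upper bound for the curvature.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

A complete simply connected Riemannian manifold of nonpositive sectional curvature is diffeomorphic to Euclidean space. If the metric is K\"ahler, the manifold is even symplectomorphic to Euclidean space, by a theorem of D.~McDuff \cite{mc}. Its complex structure is much less constrained. In complex dimension one it is that of the plane or of the disc. In higher dimensions H.~Wu \cite{wu} proved that the manifold is Stein, and it is an old problem to decide which Stein manifolds occur, especially when the curvature is strictly negative.

Most results on this problem assume quantitative curvature bounds. Y.-T.~Siu and S.-T.~Yau \cite{sy} proved that faster than quadratic decay of the curvature forces the manifold to be $\C^n$, and R.~Greene and H.~Wu \cite{gw} obtained hyperbolicity properties from slow decay. Two recent preprints \cite{oa1,oa2} show that a negative upper bound does not force the manifold to be a bounded domain. Classical examples with negative curvature are the small perturbations of the ball (R.~Greene and S.~Krantz \cite{gk}), the ellipsoids of J.~Bland \cite{bl} and the universal covers of the surfaces of G.~D.~Mostow and Y.-T.~Siu \cite{ms}. On a general strongly pseudoconvex domain, P.~Klembeck \cite{kl} obtained negative curvature near the boundary.

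In the opposite direction, a product structure is an obstruction to pinching. P.~Yang \cite{ya} proved that the polydisc of dimension at least two has no complete K\"ahler metric with bisectional curvature between two negative constants. This was extended to products by H.~Seshadri \cite{se} (for the sectional curvature) and by H.~Seshadri and F.~Zheng \cite{sz}. H.~Gaussier and H.~Seshadri \cite{gs} showed that a smooth bounded convex domain behaves like a product near an analytic disc in its boundary, so that its Kobayashi distance is not Gromov hyperbolic. Such a domain has no complete negatively pinched K\"ahler metric, see F.~Bracci, H.~Gaussier and A.~Zimmer \cite{bgz}.

One is led to ask whether these phenomena obstruct negative curvature itself, or only pinching. Rotationally symmetric metrics of negative sectional curvature on $\C^n$ are given in \cite{se}. K.~Broder and H.~Gaussier \cite{bg} recently solved a problem of N.~Mok by constructing complete K\"ahler metrics with {\it bisectional} curvature at most $-1$ on certain products. Their method uses holomorphic immersions, which do not preserve the sign of the sectional curvature. As far as we know, the existence of a complete K\"ahler metric of negative sectional curvature was open even for the bidisc.

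\vspace{2mm}
We answer the existence question for all simply connected manifolds. Call {\it simple exhaustion} of a complex manifold a $C^\infty$ strictly plurisubharmonic exhaustion function which has exactly one critical point, this point being nondegenerate. We write $\sec$ for the Riemannian sectional curvature.

\begin{theorem}\label{main-thm}
For a connected complex manifold $X$ of dimension $n\ge1$ the following are equivalent.

$(a)$ $X$ is simply connected and has a complete K\"ahler metric with $\sec\le0$.

$(b)$ $X$ has a simple exhaustion.

$(c)$ $X$ is simply connected and has a complete K\"ahler metric with
\begin{equation}\label{main-eq}
-1\ \le\ \sec\ \le\ -\frac{c}{(2+r)^2\log(2+r)},
\end{equation}
where $c>0$ is a constant and $r$ is the distance to a fixed point.
\end{theorem}

The implication $(a)\Rightarrow(b)$ is Wu's argument. The new one is $(b)\Rightarrow(c)$, and the metric we construct has negative definite curvature operator on $(1,1)$-vectors.

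The order of decay in (\ref{main-eq}) cannot be improved in general. Indeed, if $\sec\le0$ everywhere and $\sec\le-(1+\varepsilon)/(r^2\log r)$ for large $r$, the Hessian comparison theorem yields a nonconstant plurisubharmonic function bounded from above (see \cite{mi,gw}), and there is none on $\C^n$.

\begin{corollary}\label{ex-cor}
The following manifolds have complete K\"ahler metrics satisfying {\rm(\ref{main-eq})}:

$(i)$ every star-shaped pseudoconvex domain in $\C^n$, and in particular every convex domain, the polydisc and every bounded symmetric domain;

$(ii)$ every product of manifolds satisfying $(a)$;

$(iii)$ the Teichm\"uller space of a closed surface of genus at least two.
\end{corollary}

On the polydisc, Yang's theorem shows that the right-hand side of (\ref{main-eq}) cannot be replaced by a negative constant. On strongly pseudoconvex domains our construction does give pinching.

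\begin{theorem}\label{pinch-thm}
Let $D$ be a smoothly bounded relatively compact domain in a complex manifold. Assume that there is a smooth strictly plurisubharmonic function on $\overline D$, constant on $\partial D$, which has exactly one critical point in $\overline D$, this point being nondegenerate. Then $D$ has a complete K\"ahler metric with sectional curvature between two negative constants.

A simply connected, smoothly bounded, strongly pseudoconvex domain in $\C^2$ has such a metric if and only if its boundary is diffeomorphic to $S^3$.
\end{theorem}

Our last result shows that the lower curvature bound cannot be removed from the obstruction of \cite{bgz}.

\begin{theorem}\label{disc-thm}
For every $n\ge2$ there is a bounded convex domain in $\C^n$ whose boundary is $C^\infty$ and contains an analytic disc, and which has a complete K\"ahler metric with $\sec\le-1$.
\end{theorem}

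This K\"ahler metric is Gromov hyperbolic, whereas the Kobayashi distance of the same domain is not, by \cite[Theorem 1.1]{gs}. Our method does not decide the following question: \vspace{2mm}

{\it Does the bidisc have a complete K\"ahler metric with $\sec\le-1$, the curvature being necessarily unbounded from below?} \vspace{2mm}

Let us describe the proofs. They bear some resemblance to the argument of \cite{gs}. There the domain is cut into slices transverse to a normal direction, and the geometry is read from the rate at which the slices change with the depth. Near a boundary disc they change so slowly that the Kobayashi metric is close to a product. Here we slice $X$ by the level sets of a simple exhaustion $u$, and we prescribe the rate of change by taking a K\"ahler potential of the form $\chi(u)$. The factor $\chi'$ measures the size of the slices in the complex tangential directions.

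Composing $u$ with a rapidly increasing convex function is a classical device, but rapid growth is not the right condition here. For instance, the potential $e^{\lambda u}$ with $u=\log|z|^2$ is flat along complex lines through the origin, however large the constant $\lambda$ is. The quantity that matters is
$$\kappa=\big(\log(\chi''/\chi')\big)'.$$
We show that the suitably normalized curvature tensor is the sum of a negative definite term of size at least $\kappa$ and of an error bounded {\it independently of $\chi$}. The error involves $1/|\partial u|^2$, and this is where the hypothesis on critical points is used. It then remains to solve an ordinary differential equation. Related curvature computations go back to E.~Calabi \cite{ca} for potentials with circular symmetry, and to \cite{kl,cy} for $\chi(t)=-\log(T-t)$.

For Theorem \ref{disc-thm} we use a domain whose slices have the infinitely flat profile studied in \cite{gs}, chosen so that the error has the favourable sign.

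\section{Notations and Definitions}

$\bullet$ $\Delta$ is the unit disc, smooth means $C^\infty$, and $N=2(n+1)$, where $n$ is the complex dimension. Tensors are measured with the Hilbert--Schmidt norm. \vspace{2mm}

$\bullet$ The K\"ahler metric with potential $\varphi$ is $g=(\varphi_{i\bar j})$. If $V$ is a $(1,0)$-vector, the real vector $V+\bar V$ has squared length $2g(V,\bar V)$. \vspace{2mm}

$\bullet$ $Q$, or $Q^g$, is the {\it opposite} of the curvature tensor of $g$:
$$Q_{i\bar jk\bar l}=\varphi_{i\bar jk\bar l}-\sum_{p,q} g^{p\bar q}\varphi_{ik\bar q}\,\varphi_{\bar j\bar lp}.$$

$\bullet$ For a $(1,0)$-vector $v$ and a Hermitian matrix $\xi=(\xi^{i\bar j})$ we set
$$Q[v]=\sum Q_{i\bar jk\bar l}\,v_i\bar v_jv_k\bar v_l,\qquad Q(\xi)=\sum Q_{i\bar jk\bar l}\,\xi^{i\bar j}\xi^{k\bar l}.$$
The same notation is used for any tensor that is symmetric in $(i,k)$ and in $(j,l)$. Such a tensor is determined by its quartic form $v\mapsto Q[v]$, and $|Q(\xi)|\le|Q|\,|\xi|^2$. \vspace{2mm}

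$\bullet$ If $V+\bar V$ and $W+\bar W$ are orthonormal, the sectional curvature of their span is $-Q(\xi)$, where $\xi^{i\bar j}=\sqrt{-1}\,(V_i\bar W_j-W_i\bar V_j)$. Here $|\xi|_g^2=\frac12+2|g(V,\bar W)|^2$ lies in $[\frac12,1]$. Hence, for $0<A_1\le A_2$,
\begin{equation}\label{sec-eq}
A_1|\xi|_g^2\le Q(\xi)\le A_2|\xi|_g^2\ \text{ for all }\xi\quad\Longrightarrow\quad -A_2\le\sec\le-\frac{A_1}{2}.
\end{equation}

$\bullet$ $\max_\eta$ is the regularized maximum of \cite[Chapter I, Lemma 5.18]{de}. It is smooth, convex and nondecreasing in each variable, its partial derivatives add up to $1$, and $\max\le\max_\eta\le\max+\eta$. A variable that is smaller than another one by at least $2\eta$ may be omitted, and $\max_\eta(t)=t$.

\begin{definition}\label{adm-def}
Let $0<T\le\infty$, and let $\chi:[0,T)\to\R$ be smooth with $\chi'>0$ and $\chi''>0$. We set
$$\lambda=\frac{\chi''}{\chi'},\qquad \kappa=\frac{\lambda'}{\lambda},\qquad \ell(t)=\int_0^t\sqrt{\chi''(\tau)}\,d\tau.$$
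We say that $\chi$ is {\it admissible} if $0<\kappa\le\lambda$ and $0\le\kappa'\le\lambda^2$.
\end{definition}

For an admissible $\chi$ we have $(\log(\lambda/\chi'))'=\kappa-\lambda\le0$. Thus $\lambda/\chi'$ is bounded.

\section{Proof of Theorem \ref{main-thm}}

Let $u$ be a smooth strictly plurisubharmonic function and let $h$ be the K\"ahler metric with potential $u$. Let $S=(\nabla_i\nabla_ku)$ be the $(2,0)$-part of the Hessian of $u$ with respect to $h$. We set
\begin{equation}\label{mu-eq}
s=|\partial u|_h^2,\qquad \mu=|Q^h|_h+\frac{2|S|_h+|S|_h^2}{s},
\end{equation}
where the quotient is understood to be $0$ at points where $S=0$. We first normalize $u$ near its critical point.

\begin{proposition}\label{norm-prop}
Let $u$ be a simple exhaustion with critical point $o$. After modifying $u$ in an arbitrarily small neighbourhood of $o$ and adding a constant, we may assume the following. \vspace{2mm}

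\noindent{\bf (1)} $u$ is a simple exhaustion with critical point $o$, and $u\ge u(o)=0$. \vspace{2mm}

\noindent{\bf (2)} $u=|z|^2$ in some holomorphic coordinates centred at $o$. \vspace{2mm}

\noindent{\bf (3)} $\mu$ is finite and continuous on $X$.
\end{proposition}

\noindent{\bf Proof of Proposition \ref{norm-prop}.} The point $o$ is the minimum of $u$, and we may suppose that $u(o)=0$. Choose holomorphic coordinates centred at $o$ and small numbers $\alpha,\rho>0$ such that, on $\{|z|\le2\rho\}$, the real Hessian of $u$ is positive definite and $u\ge2\alpha|z|^2$. On this ball replace $u$ by
$$\tilde u={\max}_\eta\Big(u,\ \alpha|z|^2+\frac{\alpha\rho^2}{2}\Big),\qquad\eta=\frac{\alpha\rho^2}{8}.$$
Then $\tilde u=u$ for $\rho\le|z|\le2\rho$, and $\tilde u=\alpha|z|^2+\alpha\rho^2/2$ near $0$. The real Hessian of $\tilde u$ is positive definite on the ball. Hence $\tilde u$ is strictly plurisubharmonic and $0$ is its only critical point there. Subtracting a constant and dilating the coordinates gives (1) and (2).

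By (2), both $Q^h$ and $S$ vanish near $o$. Since $s>0$ on $X\setminus\{o\}$, we get (3). \qed

\vspace{2mm}
We now deduce the theorem from Propositions \ref{curv-prop} and \ref{ode-prop} below. Clearly $(c)$ implies $(a)$. If $(a)$ holds, the function $r^2$ is a smooth exhaustion with a single critical point, and its Riemannian Hessian is positive definite by comparison with Euclidean space. As the metric is K\"ahler, $r^2$ is strictly plurisubharmonic. This gives $(b)$.

Assume $(b)$. By Morse theory $X$ is contractible. Take $u$ as in Proposition \ref{norm-prop} and set
$$m(t)=N\max_{\{u\le t\}}\mu,\qquad t\ge0.$$
Proposition \ref{ode-prop}$(i)$ provides an admissible function $\chi$ on $[0,\infty)$ such that $\kappa\ge m$, $\ell(t)\to\infty$ as $t\to\infty$, and
\begin{equation}\label{decay-eq}
\frac{\kappa}{\chi'}\ \ge\ \frac{c_0}{(2+\ell)^2\log(2+\ell)}
\end{equation}
for some $c_0>0$. Let $g$ be the K\"ahler metric with potential $\chi(u)$, that is,
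\begin{equation}\label{metric-eq}
g_{i\bar j}=\chi'(u)\,h_{i\bar j}+\chi''(u)\,u_iu_{\bar j}.
\end{equation}
Since $|du(V+\bar V)|\le2|\partial u(V)|$, the squared length of $V+\bar V$ is at least $\frac12\chi''(u)\,du(V+\bar V)^2$. Hence the distance $r$ to $o$ satisfies
\begin{equation}\label{dist-eq}
\ell(u)\le\sqrt2\,r.
\end{equation}
It follows that $u$ is bounded on bounded sets, so $g$ is complete.

We have $\kappa(u)\ge N\mu$ everywhere. Proposition \ref{curv-prop} and (\ref{sec-eq}) therefore give
\begin{equation}\label{bounds-eq}
-N\,\frac{\lambda(u)}{\chi'(u)}\ \le\ \sec\ \le\ -\frac1{2N}\,\frac{\kappa(u)}{\chi'(u)}.
\end{equation}
The left-hand side is bounded. By (\ref{decay-eq}) and (\ref{dist-eq}), a constant multiple of $g$ satisfies (\ref{main-eq}). \qed

\section{The curvature of the potentials $\chi(u)$}

In this section $u$ is any smooth strictly plurisubharmonic function with values in $[0,T)$, the function $\chi$ is admissible, and $g$ is given by (\ref{metric-eq}). We work at a fixed point $p$, and functions of one variable are evaluated at $u(p)$.

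\subsection{A formula for the curvature}
Choose holomorphic normal coordinates for $h$ at $p$, rotated so that
$$u_{i\bar j}=\delta_{ij},\qquad u_{ik\bar j}=0,\qquad \partial u=\sqrt s\,dz_n\qquad\text{at }p.$$
Then $u_{ik}=S_{ik}$ and $u_{i\bar jk\bar l}=Q^h_{i\bar jk\bar l}$ at $p$. Put
$$x=\lambda s,\qquad\gamma=1+x,\qquad B=\lambda+\kappa x.$$
At $p$ we have $g=\chi'\tilde g$, where $\tilde g=\mathrm{diag}(1,\dots,1,\gamma)$. We write tangent vectors as $v=(v',v_n)\in\C^{n-1}\times\C$.

\begin{lemma}\label{formula-lem}
Let $\sigma=S(v,v)$. Then
\begin{align*}
\frac{Q[v]}{\chi'}={}&2\lambda|v'|^4+4B|v'|^2|v_n|^2+C|v_n|^4\\
&+Q^h[v]+\frac{2x(\kappa-\lambda)}{\gamma}\re(\sigma\bar v_n^2)+\frac\lambda\gamma|\sigma|^2,
\end{align*}
where
$$C=\gamma B+\kappa x+\frac{B^2}{\lambda\gamma}+\frac{\kappa'x^2}{\lambda}.$$
\end{lemma}

\noindent{\bf Proof of Lemma \ref{formula-lem}.} Let $\varphi=\chi(u)$ and denote by $\chi_j$ the $j$-th derivative of $\chi$. By the chain rule,
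\begin{align*}
\sum\varphi_{i\bar jk\bar l}\,v_i\bar v_jv_k\bar v_l={}&\chi_1Q^h[v]+\chi_2\big(2|v|^4+|\sigma|^2\big)\\
&+\chi_3s\big(4|v|^2|v_n|^2+2\re(\sigma\bar v_n^2)\big)+\chi_4s^2|v_n|^4,
\end{align*}
and
$$\sum_{i,k}\varphi_{ik\bar q}\,v_iv_k=\begin{cases}2\chi_2\sqrt s\,v_nv_q&\text{if }q<n,\\[1mm] \sqrt s\,\big((2\chi_2+\chi_3s)v_n^2+\chi_2\sigma\big)&\text{if }q=n.\end{cases}$$
To obtain $Q[v]$ we must subtract from the first expression the quantity
$$\frac{4\chi_2^2s}{\chi_1}|v'|^2|v_n|^2+\frac{s}{\chi_1\gamma}\big|(2\chi_2+\chi_3s)v_n^2+\chi_2\sigma\big|^2.$$
From the definitions of $\lambda$ and $\kappa$,
$$\frac{\chi_2}{\chi_1}=\lambda,\qquad\frac{\chi_3}{\chi_1}=\lambda(\lambda+\kappa),\qquad\frac{\chi_4}{\chi_1}=\lambda(\lambda^2+3\lambda\kappa+\kappa^2+\kappa'),$$
and $(2\chi_2+\chi_3s)/\chi_1=\lambda\gamma+B$.

We collect terms in $Q[v]/\chi_1$. The coefficient of $|v'|^4$ is $2\lambda$. That of $|v'|^2|v_n|^2$ is $4\lambda+4x(\lambda+\kappa)-4\lambda x=4B$. That of $|\sigma|^2$ is $\lambda-\lambda x/\gamma=\lambda/\gamma$. That of $2\re(\sigma\bar v_n^2)$ is
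$$x(\lambda+\kappa)-\frac{x(\lambda\gamma+B)}{\gamma}=\frac{x(\kappa\gamma-B)}{\gamma}=\frac{x(\kappa-\lambda)}{\gamma}.$$
Finally, the coefficient of $|v_n|^4$ is
\begin{multline*}
2\lambda+4x(\lambda+\kappa)+x^2\Big(\lambda+3\kappa+\frac{\kappa^2+\kappa'}{\lambda}\Big)-\frac{x(\lambda\gamma+B)^2}{\lambda\gamma}\\
=2\lambda+\lambda x+4\kappa x+\kappa x^2+\frac{(\kappa^2+\kappa')x^2}{\lambda}-\frac x\gamma\cdot\frac{B^2}{\lambda}.
\end{multline*}
Substituting $x/\gamma=1-1/\gamma$ and $B^2/\lambda=\lambda+2\kappa x+\kappa^2x^2/\lambda$, we obtain
$$\lambda+\lambda x+2\kappa x+\kappa x^2+\frac{\kappa'x^2}{\lambda}+\frac{B^2}{\lambda\gamma}.$$
This equals $C$, because $\gamma B=\lambda+\lambda x+\kappa x+\kappa x^2$. \qed

\subsection{Estimates for the curvature}

\begin{proposition}\label{curv-prop}
Assume that $\mu(p)$ is finite and that $\kappa\ge N\mu(p)$. Then for every Hermitian $\xi$ at $p$,
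$$\frac1N\,\frac{\kappa}{\chi'}\,|\xi|_g^2\ \le\ Q(\xi)\ \le\ N\,\frac{\lambda}{\chi'}\,|\xi|_g^2.$$
\end{proposition}

\noindent{\bf Proof of Proposition \ref{curv-prop}.} Put $\hat v_n=\sqrt\gamma\,v_n$, so that $(v',\hat v_n)$ are the components of $v$ in a $\tilde g$-unitary frame. Lemma \ref{formula-lem} reads $Q/\chi'=P+E$, with
\begin{align}
P[v]&=2\lambda|v'|^4+4b|v'|^2|\hat v_n|^2+a|\hat v_n|^4,\qquad b=\frac B\gamma,\quad a=\frac C{\gamma^2},\label{P-eq}\\
E[v]&=Q^h[v]+\frac{2x(\kappa-\lambda)}{\gamma^2}\re\big(\sigma\,\overline{\hat v_n}^{\,2}\big)+\frac\lambda\gamma|\sigma|^2.\label{E-eq}
\end{align}
Below, $\xi$ is written in this frame and norms without subscript refer to $\tilde g$.

We first estimate $P$. The number $b=(\lambda+\kappa x)/(1+x)$ is a weighted mean of $\lambda$ and $\kappa$, so $\kappa\le b\le\lambda$. Moreover, by admissibility,
$$0\le a-b=\frac1{\gamma^2}\Big(\kappa x+\frac{b^2\gamma}{\lambda}+\frac{\kappa'x^2}{\lambda}\Big)\le\frac{\lambda(x+\gamma+x^2)}{\gamma^2}=\lambda.$$
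Let $\xi'$ be the upper left block of $\xi$ of size $n-1$, let $\xi''=(\xi^{i\bar n})_{i<n}$, and let $\tau=\xi^{n\bar n}$. Then $|\xi|^2=|\xi'|^2+2|\xi''|^2+\tau^2$. Polarizing (\ref{P-eq}) gives
\begin{equation}\label{polar-eq}
P(\xi)=\lambda\big((\tr\xi')^2+|\xi'|^2\big)+2b\big(\tau\tr\xi'+|\xi''|^2\big)+a\tau^2.
\end{equation}
Since $\lambda\ge b$ and $a\ge b$,
$$P(\xi)\ge b\big((\tr\xi)^2+|\xi'|^2+2|\xi''|^2\big).$$
Now $\tau=\tr\xi-\sum_{i<n}\xi^{i\bar i}$, so $\tau^2\le n\big((\tr\xi)^2+|\xi'|^2\big)$. This gives the first inequality in
\begin{equation}\label{Pbound-eq}
\frac{\kappa}{n+1}|\xi|^2\le P(\xi)\le(2n+1)\lambda|\xi|^2.
\end{equation}
The second follows from (\ref{polar-eq}), using $b\le\lambda$, $a\le2\lambda$ and $(\tr\xi')^2\le(n-1)|\xi'|^2$.

We next estimate $E$. As $\tilde g\ge h$, the $\tilde g$-norms of the covariant tensors $Q^h$ and $S$ are at most their $h$-norms. If $s>0$, then
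$$\frac{x|\kappa-\lambda|}{\gamma^2}\le\frac\lambda\gamma\le\frac1s.$$
If $s=0$, then $S=0$ because $\mu(p)$ is finite. In both cases (\ref{mu-eq}) and (\ref{E-eq}) give $|E|\le\mu(p)$. Hence
$$|E(\xi)|\le\frac{\kappa}{2(n+1)}|\xi|^2.$$
Together with (\ref{Pbound-eq}), this yields $N^{-1}\kappa|\xi|^2\le Q(\xi)/\chi'\le N\lambda|\xi|^2$. The proposition follows, since $|\xi|_g=\chi'|\xi|$. \qed

\section{Admissible functions and pinched metrics}

We must make $\kappa$ larger than a given function while keeping $\kappa\le\lambda$. Equality in the latter condition makes $\lambda$ blow up in finite time. This has to be avoided for Theorem \ref{main-thm}, and it has to happen at a prescribed time for Theorem \ref{pinch-thm}.

\begin{proposition}\label{ode-prop}
$(i)$ Let $m:[0,\infty)\to[0,\infty)$ be nondecreasing. There is an admissible $\chi$ on $[0,\infty)$ such that $\kappa\ge m$, $\ell(t)\to\infty$ as $t\to\infty$, and {\rm(\ref{decay-eq})} holds.

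$(ii)$ Let $T$ and $m$ be positive numbers. There is an admissible $\chi$ on $[0,T)$ such that $\kappa\ge m$, $\ell(t)\to\infty$ as $t\to T$, and $\inf\kappa/\chi'>0$.
\end{proposition}

\noindent{\bf Proof of Proposition \ref{ode-prop}.} In both cases we construct $\lambda$, and we define $\chi$ by $\chi(0)=0$ and $\chi'(t)=\exp\int_0^t\lambda$. We shall use the functions
$$y=\frac{\lambda(0)\chi'}{\lambda},\qquad q=\frac\lambda\kappa,$$
which satisfy
\begin{equation}\label{yq-eq}
y(0)=1,\qquad(\log y)'=\lambda-\kappa,\qquad\frac{\kappa}{\chi'}=\frac{\lambda(0)}{qy}.
\end{equation}
Fix a smooth function $\theta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\vspace{2mm}
$(i)$ Choose a smooth nondecreasing function $M$ with $M(t)\ge m(t+1)+2$, and solve
$$\lambda'=\lambda\kappa,\qquad\kappa'=\lambda\kappa\cdot\theta\big(M(t)-\kappa\big),\qquad\lambda(0)=\kappa(0)=M(0).$$
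Both functions are nondecreasing, hence at least $2$. Since $\kappa'\le\lambda'$, we have $\kappa\le\lambda$, and then $0\le\kappa'\le\lambda^2$. Since $\kappa'=0$ wherever $\kappa>M$, we also have $\kappa\le M$. Thus $\lambda'\le M\lambda$, and the solution exists on $[0,\infty)$. So $\chi$ is admissible, and $\ell\to\infty$ because $\chi''\ge2$.

We check that $\kappa\ge m$. For $t\le1$ we have $\kappa(t)\ge M(0)\ge m(t)$. Suppose that $\kappa(t)<m(t)$ for some $t>1$. Then $M-\kappa\ge2$ on $[t-1,t]$, so $\kappa'=\lambda\kappa\ge\kappa^2$ there. Hence $1/\kappa$ decreases by at least $1$ on this interval. This is impossible, since $0<1/\kappa\le1/2$.

It remains to prove (\ref{decay-eq}). We have $q(0)=1$ and $q'=\lambda-\lambda\kappa'/\kappa^2\le\lambda$. Wherever $q\ge2$, this gives $q'\le2(\lambda-\kappa)=2(\log y)'$. As $y$ is nondecreasing, it follows that $q\le2+2\log y$. Moreover
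$$(\sqrt y)'\le\tfrac12\lambda\sqrt y=\tfrac12\sqrt{\lambda(0)\chi''},$$
so $\sqrt y\le1+\frac12\sqrt{\lambda(0)}\,\ell$. These two bounds and (\ref{yq-eq}) give (\ref{decay-eq}).

\vspace{2mm}
$(ii)$ We may assume that $m>1/T$. For $\Lambda\in\R$ and $\zeta\ge m$ set
$$k_\Lambda(\zeta)=m+\int_m^\zeta\theta(\tau-\Lambda)\,d\tau,\qquad T(\Lambda)=\int_m^\infty\frac{d\zeta}{\zeta\,k_\Lambda(\zeta)}.$$
Then $m\le k_\Lambda(\zeta)\le\zeta$ and $0\le k_\Lambda'\le1$, and $\zeta-k_\Lambda(\zeta)$ is bounded, locally uniformly in $\Lambda$. Hence $T(\Lambda)$ is finite and continuous. It equals $1/m$ for $\Lambda\le m-1$, and it is at least $m^{-1}\log(\Lambda/m)$ for $\Lambda\ge m$. We can therefore choose $\Lambda$ with $T(\Lambda)=T$.

The solution of $\lambda'=\lambda k_\Lambda(\lambda)$ with $\lambda(0)=m$ is defined on $[0,T)$ and tends to $\infty$ at $T$. We have $\kappa=k_\Lambda(\lambda)\in[m,\lambda]$ and $\kappa'=k_\Lambda'(\lambda)\lambda\kappa\in[0,\lambda^2]$, so $\chi$ is admissible. Since $\lambda-\kappa$ is bounded and $T$ is finite, both $y$ and $q$ are bounded. By (\ref{yq-eq}), $\inf\kappa/\chi'>0$. Finally
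$$\sqrt{m\chi''}=\lambda\sqrt y\ge\kappa=(\log\lambda)',$$
and so $\ell(t)\to\infty$ as $t\to T$. \qed

\vspace{2mm}
The second assertion of Theorem \ref{pinch-thm} relies on the following result of K.~Cieliebak and Y.~Eliashberg \cite[Chapter 16]{ce}, which is not used elsewhere in this paper.

\vspace{2mm}
\noindent{\bf Proposition A.} {\sl Let $W$ be a compact Stein domain of complex dimension two whose smooth strongly pseudoconvex boundary is diffeomorphic to $S^3$. Then $W$ has a strictly plurisubharmonic Morse function which is constant on $\partial W$ and has a unique critical point.}

\vspace{2mm}
\noindent{\bf Proof of Theorem \ref{pinch-thm}.} By the maximum principle, the given function $u$ is smaller in $D$ than on $\partial D$. Its critical point is therefore an interior minimum. We modify $u$ near that point as in Proposition \ref{norm-prop}. Then $u\ge0$, we have $D=\{u<T\}$ for some $T>0$, and $\mu$ is continuous on the compact set $\overline D$.

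Apply Proposition \ref{ode-prop}$(ii)$ with $m>N\max\mu$, and let $g$ have potential $\chi(u)$. By (\ref{dist-eq}), $g$ is complete. Proposition \ref{curv-prop} gives (\ref{bounds-eq}) again. Since $\lambda/\chi'$ is bounded and $\inf\kappa/\chi'>0$, the curvature lies between two negative constants.

Now let $D\subset\C^2$ be simply connected, smoothly bounded and strongly pseudoconvex. If $\partial D$ is diffeomorphic to $S^3$, we conclude by Proposition A. Conversely, if $D$ has a complete metric of negative curvature, it is diffeomorphic to $\R^4$. It is then connected and simply connected at infinity. Since $\partial D$ has a collar in $\overline D$, it is connected and simply connected. By Perelman's solution of the Poincar\'e conjecture it is diffeomorphic to $S^3$. \qed

\section{Examples of simple exhaustions}

We prove Corollary \ref{ex-cor} by checking condition $(b)$ of Theorem \ref{main-thm}.

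\vspace{2mm}
$(i)$ Let $D$ be pseudoconvex and star-shaped with respect to $0$, and let $\psi$ be a continuous plurisubharmonic exhaustion of $D$ with $\psi(0)<0$. Put
$$w(z)=\max\Big(0,\ \max_{0\le t\le1}\psi(tz)\Big).$$
This is a continuous plurisubharmonic exhaustion. It vanishes near $0$ and is nondecreasing along the rays issuing from $0$.

For each integer $j\ge0$, let $w_j(z)$ be the average of $w(Az)$ with respect to a smooth probability density on $GL(n,\C)$ supported very close to the identity. On the relatively compact set $\{w<j+2\}$, the function $w_j$ is plurisubharmonic, nondecreasing along rays and zero near $0$. It is smooth, because $GL(n,\C)$ acts transitively on $\C^n\setminus\{0\}$. We choose the support so small that $f_j=2jw_j-j^2$ satisfies
$$\big|f_j-w^2+(w-j)^2\big|<\tfrac1{10}.$$
Let $f(z)$ be the regularized maximum $\max_{1/10}$ of those $f_j(z)$ for which $|w(z)-j|<2$. If $j$ is an integer nearest to $w(z)$, then $f_j(z)>w(z)^2-0.35$. If $|w(z)-j|>1$, then $f_j(z)<w(z)^2-0.9$, and this index may be omitted. So $f$ is locally the regularized maximum of a fixed finite family.

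It follows that $f$ is smooth, plurisubharmonic, nondecreasing along rays and constant near $0$, and that $f\ge w^2-1$. The function $f+|z|^2$ has positive radial derivative away from $0$, and it is a simple exhaustion. Bounded symmetric domains are covered, since their Harish-Chandra realizations are convex.

\vspace{2mm}
$(ii)$ If $u_1$ and $u_2$ are simple exhaustions of $X_1$ and $X_2$, then $u_1(x_1)+u_2(x_2)$ is a simple exhaustion of $X_1\times X_2$.

\vspace{2mm}
$(iii)$ Let $u$ be the sum of the geodesic length functions of a finite filling family of simple closed curves. By S.~Wolpert \cite{wo}, $u$ is proper, its Hessian for the Weil--Petersson metric is positive definite, and any two points of Teichm\"uller space are joined by a Weil--Petersson geodesic. Hence $u$ has exactly one critical point, which is nondegenerate. Since the Weil--Petersson metric is K\"ahler, $u$ is strictly plurisubharmonic. \qed

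\section{A convex domain with discs in its boundary}

For $0\le t<1$ let
$$F(t)=\int_0^1\big(1-(1-t)^\alpha\big)\,d\alpha=1+\frac{t}{\log(1-t)}.$$
The integral shows that $F(t)=\sum_{k\ge1}c_kt^k$ with all $c_k>0$, and that $F(t)\to1$ as $t\to1$. On $\Delta\times\C^{n-1}$ we set
$$u(z,w)=F(|z|^2)+|w|^2,\qquad D=\{(z,w)\in\Delta\times\C^{n-1}:\ u(z,w)<2\}.$$
Theorem \ref{disc-thm} follows from the next two lemmas, after rescaling the metric.

\begin{lemma}\label{smooth-lem}
$D$ is a bounded convex domain with $C^\infty$ boundary, and $\partial D$ contains $\{1\}\times\{|w|<1\}$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{smooth-lem}.} The function $u$ is convex and $0\le F<1$. This gives everything except the smoothness of $\partial D$. At a boundary point with $|z|<1$ we have $u=2$ and $w\ne0$, so $du\ne0$.

At the remaining boundary points, $|z|=1$ and $|w|\le1$. Put $\delta=1-|z|^2$. Near these points $D$ is defined by
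$$\delta>0,\qquad|w|^2-1<\frac{|z|^2}{\log(1/\delta)}.$$
Let $\beta(t)=e^{-1/t}$ for $t>0$ and $\beta(t)=0$ for $t\le0$. The two conditions together are equivalent to
$$|z|^2+\beta\Big(\frac{|w|^2-1}{|z|^2}\Big)<1.$$
The left-hand side is smooth. At the points under consideration its differential is $d|z|^2\ne0$. \qed

\begin{lemma}\label{flat-lem}
The K\"ahler metric $g$ on $D$ with potential $-\log(2-u)$ is complete and has $\sec\le-1/2$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{flat-lem}.} The metric with potential $u$ is the product $h=H(z)|dz|^2+|dw|^2$, where
$$H(z)=F'(|z|^2)+|z|^2F''(|z|^2)=\sum_{k\ge1}k^2c_k|z|^{2k-2}.$$
The series shows that $H>0$ and that $\log H$ is subharmonic. Hence $Q^h[v]=H\,(\log H)_{z\bar z}\,|dz(v)|^4$ is a nonnegative multiple of $|dz(v)|^4$. Since the $(2,0)$-Hessian of $|w|^2$ vanishes, $S$ is a multiple of $dz\otimes dz$.

For $\chi(t)=-\log(2-t)$ we have $\chi'=\lambda=\kappa$ and $\kappa'=\lambda^2$, so $\chi$ is admissible. The decomposition $Q/\chi'=P+E$ of (\ref{P-eq}) and (\ref{E-eq}) holds at every point, by Lemma \ref{formula-lem}. Here $b=\lambda$ and $a=2\lambda$, and (\ref{polar-eq}) becomes
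$$P(\xi)=\lambda\big((\tr\xi)^2+|\xi|_{\tilde g}^2\big).$$
The middle term of (\ref{E-eq}) vanishes. Thus $E[v]$ is a nonnegative multiple of $|dz(v)|^4$, and $E(\xi)$ is a nonnegative multiple of $(\xi^{z\bar z})^2$. Therefore
$$Q(\xi)\ge\chi'\lambda|\xi|_{\tilde g}^2=|\xi|_g^2,$$
which gives $\sec\le-1/2$.

Consider a path in $D$ that leaves every compact set. Along it, either $\sup u=2$ or $\sup|z|=1$. In the first case its length is infinite by (\ref{dist-eq}). In the second case we use $g\ge h/2$. For $0<\delta\le1/2$,
$$F''(1-\delta)=\frac1{\delta^2}\int_0^1\alpha(1-\alpha)\delta^\alpha\,d\alpha\ \ge\ \frac{c}{\delta^2(\log\delta)^2}$$
with $c>0$, as one sees by keeping only the range $\alpha\le1/(4|\log\delta|)$. Since $\int_0^{1/2}d\delta/(\delta|\log\delta|)=\infty$, the metric $H|dz|^2$ is complete on $\Delta$. So the length is infinite in this case too. \qed

\end{document}
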